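\documentclass[12pt]{amsart}

\usepackage{fullpage}
\usepackage{amssymb}

\newcommand\g{\mathfrak g}
\newcommand\fb{\mathfrak b}
\newcommand\fn{\mathfrak n}
\newcommand\ft{\mathfrak t}
\newcommand\bZ{\mathbb Z}
\newcommand\bQ{\mathbb Q}
\newcommand\bR{\mathbb R}
\newcommand\bC{\mathbb C}
\newcommand\bk{\Bbbk}
\newcommand\cS{\mathcal S}
\newcommand\cY{\mathcal Y}
\newcommand\cZ{\mathcal Z}
\newcommand\sub{\subseteq}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Stab}{Stab}

\numberwithin{equation}{section}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}

\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\title{On the Kac--Weisfeiler conjecture for simple Lie algebras in bad characteristic}
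\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\g$ be the Lie algebra of a simple, simply connected algebraic group $G$ in
characteristic $p>0$. The Kac--Weisfeiler conjecture predicts that
$p^{\frac12\dim G\cdot\chi}$ divides the dimension of every $\g$-module with
$p$-character $\chi$; Premet proved this for very good $p$. Using leading terms of
invariants in a PBW-filtration, we show that the conjecture is false for all other
primes, including the bad primes for which $\g$ is simple. For non-special $p$ we
determine which baby Verma modules with regular nilpotent $p$-character are simple.
For example, $E_8$ has a simple module of dimension $5^{119}$ in characteristic $5$,
where the conjecture predicts a multiple of $5^{120}$.
\end{abstract}

\maketitle

\section{Introduction}

The dimensions of simple modules for modular Lie algebras were related to coadjoint
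orbits by Weisfeiler and Kac in \cite{WK}. Let $G$ be a simple, simply connected
algebraic group over an algebraically closed field $\bk$ of characteristic $p>0$, with
Lie algebra $\g$. For $\chi\in\g^*$, let $U_\chi(\g)$ be the reduced enveloping algebra
and let $d_\chi=\frac12\dim G\cdot\chi$. The \emph{Kac--Weisfeiler conjecture} asserts
that $p^{d_\chi}$ divides the dimension of every finite-dimensional
$U_\chi(\g)$-module. Premet proved it in \cite{Pr1} for $p$ \emph{very good}, that is,
good for $G$ and prime to the index of the root lattice in the weight lattice; see also
\cite[\S7]{Ja1}. Goodwin, R\"ohrle and Ubly showed in \cite{GRU} that the bound is
attained in types $G_2$, $F_4$, $E_6$ and $E_7$ for $p\gg0$, by finding $1$-dimensional
representations of finite $W$-algebras. Premet and Topley \cite{PT} extended this to
all types and all very good $p$, and the modules attaining the bound are the subject of
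current work \cite{GTW,We}.

These results all exclude the bad primes. There the best lower bound known to us is
that of Premet and Skryabin \cite{PS} for nilpotent $\chi$, in which $d_\chi$ is
replaced by $d'_\chi=\frac12\codim\g_\chi$, where
$\g_\chi=\{x\in\g\mid\chi([x,\g])=0\}$. Stabilizers need not be smooth in bad
characteristic, so this is weaker than the conjecture: for $E_8$, $p=5$ and $\chi$
regular nilpotent we have $d'_\chi=119$ and $d_\chi=120$. As far as we know, the
conjecture has remained open at such primes. Our main theorem settles it.

\begin{thm}\label{T:main}
The Kac--Weisfeiler conjecture holds for $G$ if and only if $p$ is very good. If $p$
is not very good, $(G,p)\ne(G_2,3)$ and $\chi$ is regular nilpotent, then $U_\chi(\g)$
has a simple module of dimension less than $p^{d_\chi}$.
\end{thm}

The substance of the theorem lies in the cases where $p$ is bad and $\g$ is simple, so
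that the counterexamples are faithful modules. These cases are
\begin{equation}\label{e:list}
(G_2,2),\quad(F_4,3),\quad(E_6,2),\quad(E_7,3),\quad(E_8,5),\quad(E_8,3),\quad(E_8,2).
\end{equation}
At the other primes that are not very good, $\g$ has a non-zero proper ideal, and the
failure of the conjecture is less surprising. For $(G_2,2)$ we have
$\g\cong\mathfrak{psl}_4$, so this case may be known to experts. We know of no earlier
counterexample for the other six pairs.

Our approach has parallels with that of \cite{GRU}. There, generators of a finite $W$-algebra are
found by solving linear invariance equations, the weights of a torus decide which
PBW-monomials can occur, and the bad primes are inverted before reducing modulo $p$. We
set up equations of the same kind in a one-parameter family of Verma modules, and
reduce them modulo the primes that are inverted in \cite{GRU}. No machine computation is
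required, because we only need the leading term of a solution on a transversal slice,
and this is forced by its weight. At a bad prime, the roots that survive on the slice
can span a sublattice of the weight lattice whose quotient has $p$-torsion. A suitable
product of invariants then has weight zero modulo $p$, although its leading term is not
a $p$th power. This yields a non-scalar endomorphism of a baby Verma module. The
invariants themselves are versions of the elements of Shapovalov \cite{Sh}, whose
reduction modulo $p$ was studied by Franklin \cite{Fr}.

\smallskip

The construction accounts for all reducibility at a regular nilpotent $p$-character.
To state this, call $p$ \emph{special} if $p=2$ and $G$ has type $A_1$, $B_n$, $C_n$ or
$F_4$, or if $p=3$ and $G$ has type $G_2$. For a weight $\lambda$, let
$Z_\chi(\lambda)$ be the baby Verma module, and let $W_\lambda$ be the stabilizer of
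$\lambda$ modulo $p$ for the dot action of the Weyl group $W$. A subgroup of $W$ is
\emph{parabolic} if it is conjugate to one generated by simple reflections.

\begin{thm}\label{T:simple}
Let $p$ be non-special and let $\chi$ be regular nilpotent. Then $Z_\chi(\lambda)$ is
simple if and only if $W_\lambda$ is a parabolic subgroup of $W$.
\end{thm}

For very good $p$ all of these modules are simple, see \cite{FP} and \cite[\S10]{Ja1}.
The sufficiency of the condition follows by standard methods; its necessity is the new
part.

\smallskip

In five of the cases in \eqref{e:list} we obtain the exact dimensions. They show that
the bound of Premet and Skryabin is attained.

\begin{thm}\label{T:dim}
Let $(G,p)$ be one of $(G_2,2)$, $(F_4,3)$, $(E_6,2)$, $(E_7,3)$ and $(E_8,5)$, and let
$\chi$ be regular nilpotent. Up to isomorphism, $U_\chi(\g)$ has exactly one simple
module of dimension $p^{d_\chi-1}$, and its other simple modules have dimension
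$p^{d_\chi}$. Consequently $U_\chi(\g)\cong\Mat_{p^{d_\chi-1}}(H)$, where $H$ is an
algebra of dimension $p^{\dim\g_\chi}$ with exactly one $1$-dimensional representation.
\end{thm}

The algebra $H$ takes the place of the reduced finite $W$-algebra of \cite{Pr2}. So, as
in \cite{GRU}, the smallest module corresponds to a $1$-dimensional representation,
but it is now smaller than the conjecture allows.

Section \ref{S:prelim} fixes notation and contains two lemmas on root systems. Section
\ref{S:bounds} bounds the composition length of $Z_\chi(\lambda)$ from above. The
endomorphisms are constructed in Section \ref{S:constr}, and the three theorems are
deduced in Section \ref{S:results}. In Section \ref{S:example} we illustrate the
construction for $E_8$ and verify the case of $G_2$ by hand.

\section{Preliminaries}\label{S:prelim}

\subsection{}
Fix a maximal torus $T$ in a Borel subgroup $B$ of $G$, and let $B_u$ be the unipotent
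radical of $B$. Let $\Phi\supseteq\Phi^+$ be the roots and the positive roots, and put
$N=|\Phi^+|$. The simple roots $\alpha_1,\dots,\alpha_r$ and fundamental weights
$\omega_1,\dots,\omega_r$ are numbered as in \cite{Bo}. We write $Q\sub P$ for the root
and weight lattices, $\rho=\sum_i\omega_i$ and $w\cdot\lambda=w(\lambda+\rho)-\rho$.
Thus
\[
W_\lambda=\{w\in W\mid \lambda-w\cdot\lambda\in pP\}\qquad(\lambda\in P).
\]
If $p$ is non-special, then no root lies in $pP$, and the ratio of the squared lengths
of a long and a short root is prime to $p$.

We have $\g=\fn^-\oplus\ft\oplus\fn$ and $\fb=\ft\oplus\fn$, with $\ft^*=P\otimes\bk$.
For $\alpha\in\Phi^+$, let $e_\alpha\in\fn$ and $f_\alpha\in\fn^-$ be the root vectors
of a Chevalley basis, and let $h_\alpha=[e_\alpha,f_\alpha]$. The subalgebra
$\cZ=\bk[f_\alpha^p\mid\alpha\in\Phi^+]$ of $U(\fn^-)$ is central in $U(\g)$. A vector
in a $\g$-module is \emph{singular of weight $\eta$} if $\fn$ annihilates it and $\ft$
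acts on it by $\eta$.

\subsection{}
Let $\fb^\perp\sub\g^*$ be the annihilator of $\fb$. For $\xi\in\fb^\perp$ and
$\lambda\in P$, the baby Verma module
$Z_\xi(\lambda)=U_\xi(\g)\otimes_{U_0(\fb)}\bk_\lambda$ depends only on $\lambda$ modulo
$pP$. It is free over $U_\xi(\fn^-)$ on a singular vector $v$, so it has dimension
$p^N$. Twisting it by $b\in B$ gives $Z_{b\cdot\xi}(\lambda)$.

The elements of $G\cdot\fb^\perp$ are called nilpotent. They form finitely many
$G$-orbits in every characteristic; see \cite{HS}, \cite{Xu} and the references there.
Let
\[
\Omega=\{\xi\in\fb^\perp\mid\xi(f_{\alpha_i})\ne0\text{ for }i=1,\dots,r\}.
\]
The elements of $G\cdot\Omega$ are called \emph{regular nilpotent}. The next lemma is
well known; we include the proof since $p$ is arbitrary.

\begin{lem}\label{L:orbit}
The set $\Omega$ is a single $B$-orbit, and $d_\xi=N$ for $\xi\in\Omega$.
\end{lem}

\begin{proof}
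The functions $\xi\mapsto\xi(f_{\alpha_i})$ on $\fb^\perp$ are $B$-semi-invariant, so
$\Omega$ is $B$-stable. For $w\ne1$, the subalgebra $w^{-1}(\fb)$ contains some
$f_{\alpha_i}$. Hence, by the Bruhat decomposition, $\xi\in\Omega$ and
$g\cdot\xi\in\fb^\perp$ imply $g\in B$. It follows that $B$ has finitely many orbits on
$\Omega$; let $B\cdot\xi$ be the dense one. Then $B_u\cdot\xi$ has dimension at least
$N-r$, and it is closed because $B_u$ is unipotent. So it is the whole
$(N-r)$-dimensional affine space of those $\xi'\in\fb^\perp$ that agree with $\xi$ on
all $f_{\alpha_i}$. Applying $T$ gives $\Omega=B\cdot\xi$. As $G_\xi\sub B$, we get
$\dim G\cdot\xi=\dim G/B+\dim\Omega=2N$.
\end{proof}

From now on, $\chi\in\Omega$ is the form with value $1$ on each $f_{\alpha_i}$ and
value $0$ on the other elements of the Chevalley basis.

\subsection{}
A \emph{subsystem} is a subset $\Sigma\sub\Phi$ that is stable under the group
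$W(\Sigma)$ generated by its reflections. Each $x\in P$ defines a subsystem
\[
\Phi_x=\{\alpha\in\Phi\mid\langle x,\alpha^\vee\rangle\in p\bZ\}.
\]
The following two lemmas belong to Steinberg's theory of torsion primes \cite{St}. In
their proofs, $W_a(\Sigma)=\bZ\Sigma\rtimes W(\Sigma)$ is the group generated by the
reflections in the hyperplanes $\langle\,\cdot\,,\alpha^\vee\rangle=n$, for
$\alpha\in\Sigma$ and $n\in\bZ$.

\begin{lem}\label{L:stab}
Let $\Sigma$ be a subsystem, $x\in P$ and $w\in W(\Sigma)$. Then $x-wx\in p\bZ\Sigma$ if
and only if $w\in W(\Sigma\cap\Phi_x)$.
\end{lem}

\begin{proof}
The first condition says that $w$ is the linear part of an element of $W_a(\Sigma)$
fixing $x/p$. The stabilizer of $x/p$ is generated by the reflections that it contains
\cite[Ch.~V, \S3.3]{Bo}, and their linear parts are the $s_\alpha$ with
$\alpha\in\Sigma\cap\Phi_x$.
\end{proof}

\begin{lem}\label{L:torsion}
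Let $\Sigma$ be a subsystem, and let $\gamma\in P$ have order $p$ in $P/\bZ\Sigma$.
Then there exist $x\in P$ and $w\in W(\Sigma)$ with $x-wx\in p(\gamma+\bZ\Sigma)$.
\end{lem}

\begin{proof}
The group $(\bZ\Sigma+\bZ\gamma)\rtimes W(\Sigma)$ permutes the alcoves in $\bR\Sigma$.
It contains $W_a(\Sigma)$ as a normal subgroup of index $p$, and $W_a(\Sigma)$ acts
simply transitively on the alcoves. So the stabilizer of an alcove has order $p$, and it
has a generator $\tau:y\mapsto wy+\gamma'$ with $w\in W(\Sigma)$ and
$\gamma'\in\gamma+\bZ\Sigma$. Put $x=\sum_{j=0}^{p-1}\tau^j(0)\in P$. Then $\tau$ fixes
$x/p$, which means that $x-wx=p\gamma'$.
\end{proof}

\section{Bounding the length}\label{S:bounds}

Let $\ell(\lambda)$ be the composition length of $Z_\chi(\lambda)$. This section gives
two upper bounds for $\ell(\lambda)$; neither is needed for Theorem \ref{T:main}. The
methods are standard, compare \cite[\S\S10--11]{Ja1}, but they are usually presented
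under hypotheses that exclude bad primes.

\begin{lem}\label{L:blocks}
The module $Z_\chi(\lambda)$ has a unique simple quotient $L_\chi(\lambda)$, and every
simple $U_\chi(\g)$-module is of this form. Moreover:
\begin{enumerate}
\item $Z_\chi(w\cdot\lambda)\cong Z_\chi(\lambda)$ for all $w\in W$;
\item $L_\chi(\lambda')$ is a composition factor of $Z_\chi(\lambda)$ only if
$\lambda'\in W\cdot\lambda+pP$, so that $\dim L_\chi(\lambda)=p^N/\ell(\lambda)$;
\item $Z_\chi(-\rho)$ is simple.
\end{enumerate}
\end{lem}

\begin{proof}
Shifting by the character $\chi$ of $\fn^-$ identifies $U_\chi(\fn^-)$ with the local
algebra $U_0(\fn^-)$. So $Z_\chi(\lambda)$ has a unique maximal submodule. Every
non-zero $U_\chi(\g)$-module contains a non-zero singular vector with weight in $P/pP$,
which gives the second assertion.

Choose $a\ge1$ congruent to $\langle\lambda+\rho,\alpha_i^\vee\rangle$ modulo $p$. Then
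$f_{\alpha_i}^av$ is singular of weight $s_{\alpha_i}\cdot\lambda$. It generates
$Z_\chi(\lambda)$ since $f_{\alpha_i}^p=1$, and this proves (1).

For (2) and (3) we degenerate $\chi$ to $0$. Twisting a finite-dimensional
$U_\chi(\g)$-module $M$ by a suitable element of $T(\bk(\!(s)\!))$ gives a module over
$\bk(\!(s)\!)$ with $p$-character $s^2\chi$. Reducing a $\g$-stable $\bk[[s]]$-lattice
modulo $s$ gives a $U_0(\g)$-module. Its class $[M]_0$ in the Grothendieck group is
independent of the lattice and additive in $M$, and
$[Z_\chi(\lambda)]_0=[Z_0(\lambda)]$. Now (3) holds because $Z_0(-\rho)$ is the
Steinberg module, which is simple. If $L_\chi(\lambda')$ occurs in $Z_\chi(\lambda)$,
then $Z_0(\lambda)$ and $Z_0(\lambda')$ share a composition factor. By the linkage
principle for the Frobenius kernel, which holds for all $p$ \cite[II.9.15]{Ja2}, this
forces $\lambda'\in W\cdot\lambda+pP$. Together with (1), this proves (2).
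\end{proof}

\begin{prop}\label{P:index}
For every $\nu\in\lambda+\rho+pP$, the length $\ell(\lambda)$ divides the index
$[W_\lambda:\Stab_W(\nu)]$.
\end{prop}

\begin{proof}
Let $E$ be a finite-dimensional $G$-module. Then $E\otimes Z_\chi(\lambda)$ has a
filtration with factors $Z_\chi(\lambda+\eta)$, where $\eta$ runs over the weights of
$E$ with multiplicity. By Lemma \ref{L:blocks}, the multiplicity of the simple module
$Z_\chi(-\rho)$ in $E\otimes Z_\chi(\lambda)$ is the number of these $\eta$ that lie in
$-\nu+pP$. It is also $\ell(\lambda)$ times the multiplicity of $Z_\chi(-\rho)$ in
$E\otimes L_\chi(\lambda)$. The characters of $G$-modules span $\bZ[P]^W$, so we may
replace the character of $E$ by the orbit sum of $-\nu$. Hence $\ell(\lambda)$ divides
$|W\nu\cap(\nu+pP)|$, which is the stated index.
\end{proof}

The second bound is a case of the result of Premet and Skryabin \cite{PS}. We give a
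direct proof, using a variant of the Kazhdan filtration.

\begin{prop}\label{P:PS}
The dimension of every submodule of $Z_\chi(\lambda)$ is divisible by $p^{d'_\chi}$.
\end{prop}

\begin{proof}
For $x\in\fn^-$ put $\bar x=x-\chi(x)$, and give $\bar f_\alpha$ the degree
$\hgt\alpha-\frac12$. Let $F^s$ be the span of the vectors
$\bar f_{\gamma_1}\cdots\bar f_{\gamma_l}v$ of total degree at least $s$. We have
$\bar f_\alpha^p=0$, and a commutator of two generators has larger degree than their
product. So the PBW-theorem identifies $\gr Z_\chi(\lambda)$ with
$A=S(\fn^-)/(f_\alpha^p\mid\alpha\in\Phi^+)$, where $\bar x$ acts as multiplication by
$x$.

Let $y\in\fb$ be homogeneous of height $j\ge0$. We claim that $yF^s\sub F^{s-j-1/2}$,
and that $y$ induces the derivation $\partial_y$ of $A$ with
$\partial_y(x)=\chi([y,x])$ for $x\in\fn^-$. We use induction on $l$, for all $j$ at
once; the case $l=0$ holds as $yv\in\bk v$. Let $\bar f_\gamma u$ be one of the above
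vectors, of degree $s$. Then
\[
y\bar f_\gamma u=\bar f_\gamma yu+[y,f_\gamma]u.
\]
If $\hgt\gamma>j$, then $[y,f_\gamma]u\in\chi([y,f_\gamma])u+F^{s-j}$, and the scalar
$\chi([y,f_\gamma])$ vanishes unless $\hgt\gamma=j+1$. If $\hgt\gamma\le j$, then
$[y,f_\gamma]\in\fb$ has height $j-\hgt\gamma$, and $[y,f_\gamma]u\in F^{s-j}$ by
induction. This proves the claim.

Both $\fb$ and $\fn^-$ are isotropic for the form $\chi([\,\cdot\,,\cdot\,])$, which has
rank $2d'_\chi$. So $\fn^-$ has a basis $x_1,\dots,x_N$ such that the $\partial_y$ span
the same space as the $\partial/\partial x_i$ with $i\le d'_\chi$. These derivations and
the corresponding $x_i$ generate a matrix algebra of size $p^{d'_\chi}$. For any
submodule $M$, this algebra acts on $\gr M$, and the result follows.
\end{proof}

\section{The construction}\label{S:constr}

The whole of this section is the proof of the following theorem, in which $p$ is
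arbitrary.

\begin{thm}\label{T:endo}
Let $\lambda,\mu\in P$ and $w\in W(\Phi_\mu)$. Suppose that
\begin{equation}\label{e:cond}
\lambda-w\cdot\lambda\in pP\setminus p\bZ\Phi_\mu.
\end{equation}
Then $Z_\chi(\lambda)$ has a non-scalar endomorphism. In particular, it is not simple.
\end{thm}

\subsection{Input}
Let $\Pi_\mu$ be the set of simple roots of $\Phi_\mu$ for the positive system
$\Phi_\mu^+=\Phi_\mu\cap\Phi^+$. For a commutative ring $A$, let $\g_A$ be obtained by
base change from the Chevalley $\bZ$-form. For $\eta\in P\otimes A$, let $M_A(\eta)$ be
the quotient of $U(\g_A)$ by the left ideal generated by $\fn_A$ and all $h-\eta(h)$
with $h\in\ft_A$. This is the Verma module, and it is free over $U(\fn_A^-)$ on the
image $v$ of $1$.

The adjoint action of $B$ preserves this left ideal, so $B$ acts on $M_A(\eta)$. A
vector is $B_u$-invariant if and only if it is annihilated by all the divided powers
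$(\ad e_\alpha)^{(j)}$, for $\alpha\in\Phi^+$ and $j\ge1$. On $M_A(\eta)$, the operator
$\ad e_\alpha$ agrees with the action of $e_\alpha$. So $B_u$-invariant vectors are
annihilated by $\fn_A$, and the converse holds for $A=\bC$.

Let $t$ be an indeterminate, and write $M_t(\kappa)=M_{\bk[t]}(\kappa+t\mu)$ for
$\kappa\in P$. We identify $M_t(\kappa)$ with $U(\fn^-)[t]$.

\subsection{Finding invariants}

\begin{lem}\label{L:exist}
Let $\kappa\in P$ and $\beta\in\Phi_\mu^+$, and let $a\ge1$ be congruent to
$\langle\kappa+\rho,\beta^\vee\rangle$ modulo $p$. Then there is a non-zero
$\Theta\in U(\fn^-)[t]$ of $T$-weight $-a\beta$ such that $\Theta v\in M_t(\kappa)$ is
$B_u$-invariant.
\end{lem}

\begin{proof}
Consider a combination of the finitely many PBW-monomials of weight $-a\beta$ in
$M_A(\eta)$. Its invariance is a finite system of homogeneous linear equations in the
coefficients. The entries of the matrix of this system are polynomials over $\bZ$ in the
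coordinates of $\eta$, and these polynomials do not depend on $A$.

By the theorem of Verma and Bernstein--Gelfand--Gelfand \cite[Thm.~4.6]{Hu}, the system
has a non-zero solution over $\bC$ whenever $\langle\eta+\rho,\beta^\vee\rangle=a$. So
all minors of size equal to the number of unknowns vanish on this complex hyperplane.
As $\beta^\vee$ is part of a basis of the coroot lattice, these minors are divisible
over $\bZ$ by $\langle\eta+\rho,\beta^\vee\rangle-a$. They therefore vanish at the point
$\eta=\kappa+t\mu$ of $P\otimes\bk(t)$, since $\mu(h_\beta)=0$ in $\bk$. Take a non-zero
solution over $\bk(t)$ and clear denominators.
\end{proof}

\subsection{Determining leading terms}
We filter $U(\g)[t]$ by total degree, with $t$ and the elements of $\g$ in degree one.
For non-zero $u\in U(\fn^-)[t]$, let $\gr u\in S(\fn^-)[t]$ be its leading term. We
define
\[
\sigma(u)\in\bk[f_\alpha\mid\alpha\in\Phi_\mu^+]
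\]
by substituting $t=1$, and $f_\alpha=0$ for $\alpha\notin\Phi_\mu$, in $\gr u$. As
$S(\fn^-)[t]$ is a domain, we have $\sigma(uu')=\sigma(u)\sigma(u')$.

\begin{lem}\label{L:lead}
In Lemma \ref{L:exist}, suppose that $\beta\in\Pi_\mu$. Then $\sigma(\Theta)$ is a
non-zero scalar multiple of $f_\beta^a$.
\end{lem}

\begin{proof}
The quotient filtration on $M_t(\kappa)$ is $B$-stable, and it agrees with the
filtration by total degree on $U(\fn^-)[t]$. The associated graded module is the quotient
of $S(\g)[t]$ by the ideal generated by $\fn$ and all $h-t\mu(h)$ with $h\in\ft$. Extend
$\mu$ to $\g$ by zero on the root spaces. Setting $t=1$ in the homogeneous element
$\gr\Theta$ then gives a non-zero $B_u$-invariant function on $\mu+\fb^\perp$. Its
restriction to the slice
\[
\cS=\{\xi\in\mu+\fb^\perp\mid\xi(f_\alpha)=0\text{ for all }
\alpha\in\Phi^+\setminus\Phi_\mu\}
\]
is $\sigma(\Theta)$.

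For $\alpha,\alpha'\in\Phi^+$ we have
$\mu([e_\alpha,f_{\alpha'}])=\delta_{\alpha,\alpha'}\,\mu(h_\alpha)$, and
$\mu(h_\alpha)\ne0$ for $\alpha\notin\Phi_\mu$. So the action map
$B_u\times\cS\to\mu+\fb^\perp$ has surjective differential at $(1,\mu)$, and hence is
dominant. Thus a non-zero invariant function cannot vanish on $\cS$, and
$\sigma(\Theta)\ne0$. Finally, $\sigma(\Theta)$ has $T$-weight $-a\beta$. Since $\beta$
is simple in $\Phi_\mu^+$, the only monomial of this weight is $f_\beta^a$.
\end{proof}

\subsection{Multiplying invariants}
Write $w=s_{\beta_l}\cdots s_{\beta_1}$ with $\beta_j\in\Pi_\mu$. Starting from
$\lambda_0=\lambda$, define $a_j\in\{1,\dots,p\}$ and $\lambda_j\in P$ by
\[
a_j\equiv\langle\lambda_{j-1}+\rho,\beta_j^\vee\rangle\pmod p,\qquad
\lambda_j=\lambda_{j-1}-a_j\beta_j.
\]
Then $\lambda_j\equiv s_{\beta_j}\cdot\lambda_{j-1}$ modulo $p\bZ\Phi_\mu$, so
$\lambda_l\equiv w\cdot\lambda$ modulo $p\bZ\Phi_\mu$. Write
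$\lambda-\lambda_l=\sum_{\beta\in\Pi_\mu}n_\beta\beta$. By \eqref{e:cond}, this weight
lies in $pP$, but some $n_\beta$ is not divisible by $p$.

Let $\Theta_j$ be given by Lemma \ref{L:exist} for $\lambda_{j-1}$, $\beta_j$ and $a_j$.
Then $v\mapsto\Theta_jv$ defines a homomorphism
$M_t(\lambda_j)\to M_t(\lambda_{j-1})$. Put $\Theta=\Theta_l\cdots\Theta_1$. Composing
these homomorphisms, we see that $\Theta v\in M_t(\lambda)$ is singular of weight
$\lambda_l+t\mu$. This weight equals $\lambda+t\mu$, because
$\lambda-\lambda_l\in pP$. By Lemma \ref{L:lead},
\begin{equation}\label{e:sigma}
\sigma(\Theta)\in\bk^\times\prod_{\beta\in\Pi_\mu}f_\beta^{n_\beta}.
\end{equation}
This is not a polynomial in the $f_\alpha^p$. Therefore $\Theta\notin\cZ[t]$.

\subsection{Specializing}
We have $U(\fn^-)=\cZ\oplus\cY$, where $\cY$ is the free $\cZ$-module on the
non-constant PBW-monomials with all exponents less than $p$. As $\Theta\notin\cZ[t]$, we
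can write
\[
\Theta=z+t^n\Theta',\qquad z\in\cZ[t],\quad\Theta'\in\cY[t],\quad\Theta'(0)\ne0.
\]
Since $z$ is central, $zv$ is singular of weight $\lambda+t\mu$. Hence so is
$t^n\Theta'v$, and so is $\Theta'v$, because $M_t(\lambda)$ is free over $\bk[t]$.
Setting $t=0$, we find that $\Theta'(0)v\in M_\bk(\lambda)$ is singular of weight
$\lambda$.

For $\xi\in\fb^\perp$, the module $Z_\xi(\lambda)$ is obtained from $M_\bk(\lambda)$ by
setting $f_\alpha^p=\xi(f_\alpha)^p$ for all $\alpha\in\Phi^+$. Some coefficient of
$\Theta'(0)\in\cY$ is a non-zero element of $\cZ$, and it stays non-zero at some point
$\xi$ of the dense subset $\Omega$. The image of $\Theta'(0)v$ in $Z_\xi(\lambda)$ is
then a singular vector of weight $\lambda$ that is not a multiple of $v$. So
$Z_\xi(\lambda)$ has a non-scalar endomorphism. By Lemma \ref{L:orbit}, the same holds
for $Z_\chi(\lambda)$. This completes the proof of Theorem \ref{T:endo}.

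\section{Results}\label{S:results}

Let $\alpha_0$ be the highest short root, and write
$\alpha_0^\vee=\sum_ic_i\alpha_i^\vee$. Suppose that $\nu\in P$ satisfies
\[
s_i=\langle\nu,\alpha_i^\vee\rangle\ge0\quad(1\le i\le r),\qquad
s_0=p-\textstyle\sum_{i\ge1}c_is_i\ge0,
\]
that is, $\nu/p$ lies in the closed fundamental alcove. Then $\Phi_\nu$ has a base
consisting of the $\alpha_i$ with $i\ge1$ and $s_i=0$, together with $-\alpha_0$ if
$s_0=0$. This applies in particular to $\nu=\omega_i$ when $c_i=p$.

\begin{proof}[Proof of Theorem \ref{T:main}]
For very good $p$ the conjecture is Premet's theorem. Suppose that $p$ is not very good
and that $(G,p)\ne(G_2,3)$. We claim that $P/\bZ\Phi_\mu$ has an element of order $p$
for some $\mu\in P$. If $p$ divides $|P/Q|$, we take $\mu=0$. Otherwise $(G,p)$ is
$(F_4,2)$ or is listed in \eqref{e:list}. We then take $\mu=\omega_i$, where $i=4$ for
$(F_4,2)$, and $\omega_i$ is as in Table \ref{Tab:res} in the other cases. In each case,
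both $c_i$ and the coefficient of $\alpha_i$ in $\alpha_0$ are equal to $p$. So
$\bZ\Phi_\mu$ has index $p$ in $Q$, and the claim holds.

Lemma \ref{L:torsion} now gives $x\in P$ and $w\in W(\Phi_\mu)$ such that
$\lambda=x-\rho$ satisfies \eqref{e:cond}. By Theorem \ref{T:endo}, a composition factor
of $Z_\chi(\lambda)$ has dimension less than $p^N$, and $N=d_\chi$ by Lemma
\ref{L:orbit}.

For $(G_2,3)$ there is the following familiar counterexample. The short root vectors
generate an ideal $I$, and the long root subalgebra $\mathfrak{sl}_3$ maps onto
$\g/I\cong\mathfrak{psl}_3$. Let $\xi\in\g^*$ be the dual basis vector to the lowest
root vector. Then $\xi(I)=0$, and $d_\xi=3$ since the line $\bk\xi$ is stabilized by a
maximal parabolic subgroup. The form $\xi$ vanishes on a maximal parabolic subalgebra of
$\mathfrak{sl}_3$. Inducing the trivial module of this subalgebra gives a
$9$-dimensional module for $\mathfrak{psl}_3$, and hence for $U_\xi(\g)$.
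\end{proof}

\begin{proof}[Proof of Theorem \ref{T:simple}]
Put $\nu=\lambda+\rho$. Suppose first that $W_\lambda$ is parabolic. By Lemma
\ref{L:blocks}(1), we may assume that it is generated by the $s_{\alpha_j}$ for $j$ in
some set $J$. As $\alpha_j\notin pP$, the prime $p$ divides
$\langle\nu,\alpha_j^\vee\rangle$ for $j\in J$. So
$\nu-\sum_{j\in J}\langle\nu,\alpha_j^\vee\rangle\omega_j$ lies in $\nu+pP$, and it is
fixed by $W_\lambda$. Proposition \ref{P:index} gives $\ell(\lambda)=1$.

Now suppose that $W_\lambda$ is not parabolic. If $\nu-w\nu\notin pQ$ for some
$w\in W_\lambda$, then Theorem \ref{T:endo} applies with $\mu=0$. Otherwise
$W_\lambda=W(\Phi_\nu)$, by Lemma \ref{L:stab} for $\Sigma=\Phi$. The Weyl group of
$\Phi\cap\bQ\Phi_\nu$ is parabolic, so there is a root
$\alpha\in\bQ\Phi_\nu\setminus\Phi_\nu$. Modulo $p$, the weight $\nu$ vanishes on
$\bZ\Phi_\nu^\vee$ but not on $\alpha^\vee$. Hence
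\begin{equation}\label{e:tors}
\bZ\Phi^\vee/\bZ\Phi_\nu^\vee\ \text{ has an element of order }p.
\end{equation}
As $p$ is non-special, a suitably normalized invariant form identifies each coroot with
a multiple of the corresponding root by a unit of $\bZ_{(p)}$. So there is also an
element $\gamma\in Q$ of order $p$ in $Q/\bZ\Phi_\nu$.

By Lemma \ref{L:torsion}, there are $\mu\in P$ and $w\in W(\Phi_\nu)$ with
$\mu-w\mu\in pQ\setminus p\bZ\Phi_\nu$. Lemma \ref{L:stab}, applied to $x=\mu$ with
$\Sigma=\Phi$ and with $\Sigma=\Phi_\nu$, shows that
\[
w\in W(\Phi_\mu)\qquad\text{and}\qquad w\notin W(\Phi_\mu\cap\Phi_\nu).
\]
The same lemma for $x=\nu$ and $\Sigma=\Phi_\mu$ now gives
$\nu-w\nu\notin p\bZ\Phi_\mu$. On the other hand $\nu-w\nu\in pP$, because
$w\in W_\lambda$. Thus \eqref{e:cond} holds, and $Z_\chi(\lambda)$ is not simple.
\end{proof}

For the pairs in \eqref{e:list}, Table \ref{Tab:res} lists all $\lambda$ for which
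$Z_\chi(\lambda)$ is not simple, up to the dot action of $W$ and translation by $pP$. In
these cases an invariant form identifies $\chi$ with a regular nilpotent element $e$ of
$\g$. The third column records the known values of $\dim\g_\chi=\dim\g^e$, which go back
to Springer \cite{Sp}; see also the tables in \cite{Stw}. The remaining entries are
justified in the proof that follows.

\begin{table}[htb]
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|c|c|c|c|c|}
\hline
$G$ & $p$ &$\dim\g_\chi$ & $\lambda+\rho$ & $W_\lambda$ & $\dim L_\chi(\lambda)$ &
$p^{d_\chi}$\\
\hline\hline
$G_2$ & $2$ & $4$ & $\omega_1$ & $A_1+\widetilde A_1$ & $2^5$ & $2^6$\\
\hline
$F_4$ & $3$ & $6$ & $\omega_3$ & $A_2+\widetilde A_2$ & $3^{23}$ & $3^{24}$\\
\hline
$E_6$ & $2$ & $8$ & $\omega_2$ & $A_5+A_1$ & $2^{35}$ & $2^{36}$\\
\hline
$E_7$ & $3$ & $9$ & $\omega_3$ & $A_5+A_2$ & $3^{62}$ & $3^{63}$\\
\hline
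$E_8$ & $5$ & $10$ & $\omega_5$ & $2A_4$ & $5^{119}$ & $5^{120}$\\
\hline
$E_8$ & $3$ & $12$ & $\omega_2$, \ $\omega_7$ & $A_8$, \ $E_6+A_2$ &
$3^{118}$ or $3^{119}$ & $3^{120}$\\
\hline
$E_8$ & $2$ & $16$ & $\omega_1$, \ $\omega_8$ & $D_8$, \ $E_7+A_1$ &
$2^a$, $116\le a\le119$ & $2^{120}$\\
\hline
\end{tabular}
\medskip
\caption{The non-simple baby Verma modules for $\chi$ regular nilpotent}\label{Tab:res}
\end{table}

\begin{proof}[Proof of Theorem \ref{T:dim}]
Let $(G,p)$ be in \eqref{e:list}, and put $\nu=\lambda+\rho$. Since $p$ does not divide
$|P/Q|$, we have $pP\cap Q=pQ$. So $W_\lambda=W(\Phi_\nu)$ by Lemma \ref{L:stab}. We may
assume that $\nu/p$ lies in the closed fundamental alcove. With $c_0=1$, the torsion
subgroup of $\bZ\Phi^\vee/\bZ\Phi_\nu^\vee$ then has order
$\gcd\{c_i\mid i\ge0,\ s_i\ne0\}$. If $W_\lambda$ is not parabolic, then $p$ divides
this number, by \eqref{e:tors}. As $\sum_{i\ge0}c_is_i=p$, this forces $\nu=\omega_i$
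with $c_i=p$. Conversely, for such $\nu$ the subsystem $\Phi_\nu$ is proper and has rank
$r$, so $W_\lambda$ is not parabolic.

In types $E_6$ and $E_7$, the symmetries of the alcove that come from $P/Q$ permute the
nodes with $c_i=p$ transitively. So the corresponding weights form a single $W$-orbit
modulo $pP$. By Theorem \ref{T:simple}, the weights for which $Z_\chi(\lambda)$ is not
simple are therefore those in the table. For each of them, $\dim L_\chi(\lambda)$ is a
proper divisor of $p^N$ by Lemma \ref{L:blocks}(2). It is a multiple of $p^{d'_\chi}$ by
Proposition \ref{P:PS}, where $d'_\chi=N-\frac12(\dim\g_\chi-r)$. This gives the stated
dimensions.

In the first five rows $d'_\chi=N-1$, and the first assertion of the theorem follows.
A finite-dimensional algebra over $\bk$, all of whose simple modules have dimension
divisible by $n$, has the form $\Mat_n(H)$. Taking $n=p^{N-1}$ and using
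$\dim U_\chi(\g)=p^{\dim\g}$ gives the second assertion.
\end{proof}

\begin{rem}
For $E_8$ with $p=2$ or $3$ we obtain only the ranges shown in Table \ref{Tab:res}. We
also do not determine which non-regular $p$-characters violate the conjectured bound.
For the pairs in \eqref{e:list} we have
$\dim L_\chi(\lambda)\in p^{d'_\chi}\bZ$ throughout, so our counterexamples do not
affect the weaker form of the conjecture with $d'_\chi$ in place of $d_\chi$.
\end{rem}

\section{Two examples}\label{S:example}

First let $G$ be of type $E_8$ with $p=5$, and take $\mu=\omega_5$. Then $\Phi_\mu$ has
type $2A_4$. We use the standard coordinates on each factor, with simple roots
$\beta_1,\dots,\beta_4$ and $\beta'_1,\dots,\beta'_4$. After choosing the orientation of
the second diagram suitably, $P=Q$ is generated by $\bZ\Phi_\mu$ and
\[
\gamma=\tfrac15\bigl((4,-1,-1,-1,-1),\,(3,3,-2,-2,-2)\bigr).
\]
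Define $\nu=\lambda+\rho$ and $w\in S_5\times S_5$ by
\begin{align*}
\nu&=\bigl((2,1,0,-1,-2),\,(2,1,0,-1,-2)\bigr),\\
w\nu&=\bigl((-2,2,1,0,-1),\,(-1,-2,2,1,0)\bigr).
\end{align*}
Then $\lambda-w\cdot\lambda=5\gamma$, so \eqref{e:cond} holds. Up to fifth powers, the
monomial in \eqref{e:sigma} is
\[
f_{\beta_1}^4f_{\beta_2}^3f_{\beta_3}^2f_{\beta_4}\,
f_{\beta'_1}^3f_{\beta'_2}^6f_{\beta'_3}^4f_{\beta'_4}^2.
\]
Its weight $-5\gamma$ is zero in $\ft^*$, but it is visibly not a fifth power. So
$Z_\chi(\lambda)$ is not simple, and by Theorem \ref{T:dim} it has five composition
factors, each of dimension $5^{119}$.

Now let $G$ be of type $G_2$ with $p=2$. Take $\lambda=0$ and $\mu=\omega_1$, and put
$\delta=2\alpha_1+\alpha_2$. Then $\Pi_\mu=\{\alpha_2,\delta\}$, and \eqref{e:cond}
holds for $w=s_\delta s_{\alpha_2}=-1$, because $\rho=5\alpha_1+3\alpha_2$ does not lie
in $\bZ\Phi_\mu$. Here an endomorphism can be written down. The vector
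$u=f_{\alpha_2}v\in Z_\chi(0)$ is singular, and $h_{\alpha_2}u=-2u=0$. Modulo $2$, the
Chevalley relations give
\[
[e_{\alpha_1},f_\delta]=[e_{\alpha_2},f_\delta]=[e_{\alpha_1+\alpha_2},f_\delta]=0,
\qquad[e_\delta,f_\delta]=2h_{\alpha_1}+3h_{\alpha_2}=h_{\alpha_2},
\]
and $[e_\alpha,f_\delta]\in\fn$ for the two remaining positive roots $\alpha$. Hence
$f_\delta u$ is singular, of weight $-2(\alpha_1+\alpha_2)=0$. So
$v\mapsto f_\delta f_{\alpha_2}v$ is an endomorphism of $Z_\chi(0)$. In
$U_\chi(\fn^-)$ the element $f_{\alpha_2}$ is invertible and $f_\delta^2=0$. By the
PBW-theorem, the image of this endomorphism therefore has dimension $2^5$, in agreement
with Table \ref{Tab:res}.

\end{document}
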